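# Semi-classical Propagation of Wave Packets in the Lorentz Gas over Algebraically Long Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a quantum particle of large wave number $k$ moving in the plane among fixed hard disks of equal radius. Goussev and Dorfman showed that a Gaussian packet spreads according to the classical curvature equations while it is smaller than a disk, which limits the time to order $\ln k$. We prove that the same equations, applied to all classical paths, give the wave function up to the time $T=k^{1/200}$. The approximation is the leading-order Van Vleck sum, with an explicit weight that suppresses nearly grazing paths. Its squared $L^2$ error, maximized over time and averaged over the position and velocity of the packet, is $O(1/T)$. The disks may be arranged in any way that keeps the gaps between them bounded below, and the result also holds for Sinai billiards on a torus. The sum may contain exponentially many interfering terms. We control them by an energy balance for the paths that share their last collisions. As an application, we justify the double sum over paths for the Loschmidt echo on the same time interval.

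## I. Introduction

A basic question in quantum chaos is how long a wave function can be computed from classical trajectories. For the Lorentz gas, Goussev and Dorfman [1] found that the width of a small Gaussian packet is governed by Sinai's curvature equations [2], and therefore grows at the Lyapunov rate. Their calculation follows one trajectory and ends when the packet reaches the size of a scatterer. This happens at the Ehrenfest time, of order $\ln k$ for wave number $k$. They left open the description of the packet at later times.

The natural candidate is the Van Vleck sum over all classical paths. Tomsovic and Heller [3] found numerically that this sum remains accurate in the stadium billiard long after the Ehrenfest time, and argued that it lasts for a power of $k$. The main obstacle to a proof is the exponential growth of the number of paths. Errors added in absolute value become large after a logarithmic time.

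Most rigorous results concern smooth Hamiltonians and logarithmic times. Expansions about a single Gaussian hold for a fraction of the Ehrenfest time [4]. Recent work on coherent states and trace formulas also reaches times of order $\ln k$ [5], and for smooth hyperbolic dynamics any fixed multiple of $\ln k$ is accessible [6]. Schubert [7] reached times of order $k^{1/2}$ on surfaces of constant negative curvature, for horocyclic waves with analytic amplitudes. Faure and Tsujii [8] showed that an effective quantum dynamics governs the transfer operators of smooth Anosov systems at long times.

For hard convex obstacles, long-time ray constructions go back to Ikawa [9]. They assume that no obstacle meets the convex hull of two others. Open systems of a few scatterers have also been treated beyond the Ehrenfest time by scattering theory [10]. A Lorentz gas has the added difficulty that the spreading wave keeps meeting the edges of shadows, where geometrical optics fails [11]. We know of no earlier proof, for this system, that a sum over paths is accurate beyond logarithmic times.

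Here we give such a proof for times up to a fixed power of $k$. It has three ingredients.

1. Each disk is surrounded by a thin absorbing ring. The ring is almost transparent to ordinary rays, but it attenuates grazing rays by a factor that outweighs the total number of paths.
2. Paths are grouped according to their last collisions. The error of a path, relative to its amplitude, depends only weakly on its remote past. The total error is therefore controlled by the sums over these groups, and their size is controlled by an energy balance.
3. Unitarity shows that the rings have little effect on the exact evolution of most packets.

The consolidation of paths was introduced as a computational method by Kaplan and Heller [12]. The loss of memory of reflected wave fronts is central to Ikawa's work. Our contribution is a closed estimate that combines these ideas and survives the presence of shadows.

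Section II defines the semi-classical propagator and states the results. Section III contains the classical estimates, and Section IV the energy balance. In Section V we compare the sum over paths with the exact evolution. Section VI treats correlation functions and the Loschmidt echo, and Section VII is a summary.

## II. The semi-classical propagator as a weighted sum over paths

The disks have radius $1$, and the gap between any two is at least $g$, where $0<g\le 1/2$. Let $\Omega$ be their exterior, and let $P=(-\Delta)^{1/2}$ with Dirichlet conditions on $\partial\Omega$. We choose the unit of time so that $\hbar k/m=1$. The exact propagator is then

$$U(t)=\exp(-itP^2/2k).$$

We write $A\lesssim B$ if $A\le CB$ for all large $k$. Constants may depend on $g$, on the fixed auxiliary functions below, and on the ensemble of packets. They do not otherwise depend on the arrangement of the disks.

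A *ray* is a billiard trajectory without tangencies. Label the rays leaving a point $y$ by the launch angle $\theta$ and the path length $s$. Neighboring rays are a distance $B(s)\,d\theta$ apart. The width $B$ is continuous and equals $s$ on the first flight. The curvature $b=\partial_sB/B$ obeys Sinai's equations

$$\partial_sb=-b^2\ \text{ in flight},\qquad b^+=b^-+2\sec\phi\ \text{ at a collision},\tag{2.1}$$

where $\phi$ is the angle of incidence. Thus $b\ge1/s$ and $B\ge s$, and there are no caustics. A ray of length $L$ traversed in time $t$ has action $mL^2/2t$ and Van Vleck determinant $(m/t)^2L/B$.

Set

$$T=k^{1/200},\qquad \delta=T^{-5},\qquad G=C_0T,$$

where the constant $C_0(g)$ is fixed in Section III. Choose a smooth function $\beta\ge0$, supported in $[1,2]$, with integral $1$. The absorption coefficient and the optical depth of a ray $\gamma$ are

$$W(x)=\frac{9G}{\delta}\,\beta\!\left(\frac{\operatorname{dist}(x,\partial\Omega)}{\delta^2}\right),\qquad \Theta_\gamma=\int_\gamma W\,ds .$$

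On a line with impact parameter $p$ relative to a disk, $ds=r\,dr/\sqrt{r^2-p^2}$. Since $\int W\,dr=9G\delta$, a collision adds at most $CT^{-4}\sec\phi$ to $\Theta$. If $|p-1|\le\delta^2$, however, then $r^2-p^2\le9\delta^2$ on the ring, and a single crossing of the ring gives

$$\int W\,ds\ge3G.\tag{2.2}$$

We also need a cutoff on the speed. Let $0\le\chi\le1$ be supported in $[1/2,3/2]$, equal to $1$ on $[3/4,5/4]$, and satisfy the Gevrey bounds $|\chi^{(n)}|\le C^{n+1}(n!)^2$. The semi-classical propagator $K(t)$ has the kernel

$$K(x,y;t)=\frac{k}{2\pi it}\sum_{\gamma:\,y\to x}(-1)^{N_\gamma}\Big(\frac{L_\gamma}{B_\gamma}\Big)^{1/2}e^{ikL_\gamma^2/2t}\,\chi(L_\gamma/t)\,e^{-\Theta_\gamma},\tag{2.3}$$

where $N_\gamma$ is the number of collisions. The sum is finite. The propagator of Ref. [1] corresponds to keeping one path, omitting the last two factors, and expanding the action to second order.

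**Theorem 1.** *Let $\psi$ be smooth, normalized, and compactly supported at distance at least $g$ from the disks. For $1\le t\le T$,*

$$\|U(t)\psi-K(t)\psi\|\lesssim T^{90}\|\psi\|_{L^1}+\|(1-\chi(P/k))\psi\|+k^{-1}+\Gamma(\psi)^{1/2},$$

*where*

$$\Gamma(\psi)=\int_0^{2T}\|W^{1/2}\cos(sP)\psi\|^2\,ds .$$

We apply this to the Gaussian packets

$$\psi_{q,v}(y)=e^{ikv\cdot(y-q)}\psi_*(y-q),\qquad \psi_*(y)\propto\chi_0(y)\,e^{-k\,y\cdot\mathsf Ay},\qquad\|\psi_*\|=1 .$$

Here $\mathsf A$ is a fixed complex symmetric matrix with positive definite real part. The smooth cutoff $\chi_0$ equals $1$ near $0$ and is supported in $|y|\le g$.

Let $\mathbb E$ denote the average over $(q,v)$ with a fixed bounded probability density of compact support. On its support we require $q\in\Omega$, $\operatorname{dist}(q,\partial\Omega)\ge2g$, and $4/5\le|v|\le6/5$. The support may be an arbitrarily small fixed neighborhood of one phase point.

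**Theorem 2.** *For these packets,*

$$\mathbb E\sup_{1\le t\le T}\|U(t)\psi_{q,v}-K(t)\psi_{q,v}\|^2\lesssim\frac1T,\qquad T=k^{1/200}.\tag{2.4}$$

*The same bound holds for disks on a flat torus.*

This is the main result. Outside a set of packets of probability $O(T^{-1/2})$, the error is at most $T^{-1/4}$ throughout the interval. Note that $U(t)$ contains no absorption. The rings enter only the approximation.

## III. Curvature equations for long rays

### A. Itineraries

The *itinerary* of a ray is the sequence of disks that it hits. We allow the last flight to have length zero. If it has positive length, we say that the ray *arrives* at its end point.

Let $\mathbf e$ be the direction of a ray and $\mathbf n$ a unit normal to it. We fix the orientation of $(\mathbf e,\mathbf n)$ on the last flight and reflect both vectors at collisions. Orienting $\theta$ accordingly, $D=B^{-1}\partial_\theta$ is the derivative along the wave front. We give $\phi$ the sign for which the collision time $s_c$ satisfies $ds_c/d\theta=B\tan\phi$. The operator $\mathcal D=D+\tan\phi\,\partial_s$ then differentiates along the boundary. Differentiating the signed impact parameter $\sin\phi$ gives

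$$\mathcal D\phi=\sigma+b^-,\qquad\sigma=\sec\phi .\tag{3.1}$$

**Lemma 1.** *Fix a point of $\overline\Omega$ and disks $c_1,\dots,c_j$, with $j\ge1$. The directions of the rays from that point whose first collisions are with $c_1,\dots,c_j$ form an open interval, possibly empty. Each angle of incidence is monotone on it. At most one ray with a given itinerary joins two given points.*

*Proof.* Monotonicity on an interval follows from Eq. (3.1). Let $p_o(\theta)$ be the signed distance from a fixed point $o$ to the line of a flight. With the appropriate sign, $dp_o/d\theta$ is the width $B$, continued linearly to the foot of the perpendicular from $o$. It is positive if the foot lies ahead of the start of the flight.

Suppose that the directions for $c_1,\dots,c_j$ form an interval. Put the center of $c_j$ at the origin and the center of a further disk $c$ at $o=(d,0)$, with $d>2$. Let $\eta$ be the polar angle of the collision point on $c_j$, and $\omega$ the outgoing direction, with $|\omega-\eta|<\pi/2$. The angle $\eta$ is strictly monotone in $\theta$, and $d\omega/d\eta=b^+\cos\phi\ge2$. Hence $\eta$ ranges over an interval of length at most $\pi$.

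A flight aimed at the interior of $c$ has $\cos\eta>0$ and $\cos\omega>0$. The first condition selects a subinterval, on which we may take $|\eta|<\pi/2$ and $|\omega|<\pi$. The second selects a subinterval of that one. On it, $dp_o/d\theta>0$ whenever $|p_o|\le1$. The flights aimed at the interior of $c$, for which $|p_o|<1$, therefore form an interval. For the first flight the same statement is immediate. If the initial point lies on a disk, we also intersect with a half circle of directions.

Now suppose that another disk meets a flight lying between two unobstructed flights to $c$. Across the obstructed directions, the signed distance of its center increases from $-1$ to $1$. Its foot precedes that of $o$, and $B$ increases along a flight. So $p_o$ increases by more than $2$, which is impossible. This completes the induction.

Finally, let $o=(d,0)$, $d>1$, be a prescribed end point. The same argument gives $dp_o/d\theta>0$ wherever $p_o=0$, so at most one flight reaches $o$. For an end point on $c_j$, uniqueness follows from the properties of $\eta$. ∎

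From now on the source $y$ is at distance at least $g$ from the disks. Every flight except the last has length at least $g$. A ray with $L\le2T$ thus has $O(T)$ collisions, and the distances between the centers of successive disks add up to $O(T)$. For a large absolute constant $\lambda$, the sum of $e^{-\lambda\,\text{distance}}$ over all possible next centers is at most $1/2$. It follows that these rays have at most $e^{C_1T}$ itineraries, with $C_1=C_1(g)$. We take $C_0=C_1+1$.

Call a ray *regular* if $g/4\le L\le2T$ and $\Theta\le2G$. By Eq. (2.2), all its collisions have $|\sin\phi|<1-\delta^2$, and hence $\cos\phi>\delta$. This includes an arrival at a boundary point. For $s\ge g/4$ we therefore have

$$\sigma,\ |\tan\phi|,\ b\lesssim T^5,\qquad|\nabla^jW|\lesssim T^{6+10j}\quad(0\le j\le3).\tag{3.2}$$

### B. Derivatives of the amplitude

The amplitude of a ray is $a=B^{-1/2}e^{-\Theta}$. It is continuous at collisions and obeys $\partial_s\ln a=-b/2-W$. Define

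$$b_1=Db,\qquad b_2=D^2b,\qquad\alpha_1=D\ln a,\qquad\alpha_2=D^2\ln a .$$

In ray coordinates $\Delta=\partial_s^2+b\,\partial_s+D^2$, so

$$V\equiv\frac{\Delta a}{a}=\frac{b^2}{4}+W^2-\mathbf e\cdot\nabla W+\alpha_1^2+\alpha_2 .\tag{3.3}$$

Using $\partial_sD=D\partial_s-bD$ and $D\mathbf n=-b\,\mathbf e$, we find in flight

$$\begin{aligned}
\partial_sb_1&=-3bb_1,\\
\partial_sb_2&=-4bb_2-3b_1^2,\\
\partial_s\alpha_1&=-b\alpha_1-\tfrac12b_1-\mathbf n\cdot\nabla W,\\
\partial_s\alpha_2&=-2b\alpha_2-b_1\alpha_1-\tfrac12b_2-\mathbf n\cdot(\nabla^2W)\mathbf n+b\,\mathbf e\cdot\nabla W .
\end{aligned}\tag{3.4}$$

Here $\nabla^2W$ is the Hessian. Let $[z]=z^+-z^-$ be the jump at a collision. Then $[Dz]=\mathcal D[z]-\tan\phi\,[\partial_sz]$. Since $W$ vanishes near the boundary,

$$\begin{aligned}
{[b_1]}&=6\sigma\tan\phi\,(\sigma+b^-),&\qquad[b_2]&=\mathcal D[b_1]+3\tan\phi\,[bb_1],\\
[\alpha_1]&=\sigma\tan\phi,&[\alpha_2]&=\mathcal D[\alpha_1]+\tan\phi\,[b\alpha_1+\tfrac12b_1].
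\end{aligned}\tag{3.5}$$

The derivatives on the right are evaluated with Eq. (3.1) and $\mathcal Db^-=b_1^--(b^-)^2\tan\phi$.

We claim that $|z|\lesssim M_z$ on regular rays, where

$$(M_b,\,M_{b_1},\,M_{b_2},\,M_{\alpha_1},\,M_{\alpha_2})=(T^5,\,T^{16},\,T^{33},\,T^{17},\,T^{34}).\tag{3.6}$$

Each equation in (3.4) has the form $\partial_sz=-\ell_zbz+H_z$ with $\ell_z\ge1$. Both $H_z$ and $[z]$ are polynomials in $\sigma$, $\tan\phi$, derivatives of $W$, and quantities preceding $z$ in the list (3.6). When each factor is replaced by its bound, every monomial is $O(M_z/T)$. The four derivatives vanish near the source, and the term $-\ell_zbz$ is a damping. Integrating over a length $O(T)$ and adding $O(T)$ jumps proves the claim.

The same bounds hold with $B^{-1/2}$ in place of $a$. Subtracting, we see that $\nabla\Theta$ and $\Delta\Theta$ are also bounded by powers of $T$.

### C. Loss of memory

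A *word* $w$ is a finite sequence of disks in which successive disks differ. We write $\gamma\in w$ if the itinerary of $\gamma$ ends with $w$. Every ray belongs to the empty word $\varnothing$.

Fix $x\in\overline\Omega$. For $w\ne\varnothing$, let $I_w$ be the interval of directions of the rays launched from $x$ that visit $w$ in reverse order. Distinct words of the same length have disjoint intervals, so

$$\sum_{|w|=j}|I_w|\le2\pi .\tag{3.7}$$

**Lemma 2.** *Let $\gamma,\gamma'\in w\ne\varnothing$ be regular rays arriving at $x$. For each of the five quantities in (3.6),*

$$|z_\gamma(x)-z_{\gamma'}(x)|\lesssim T^{18}M_z\,|I_w| .$$

*Proof.* Let $I'\subset I_w$ be the set of directions for which all the collisions of $w$ have $|\sin\phi|<1-\delta^2$. By Lemma 1 it is an interval. It contains the backward directions of $\gamma$ and $\gamma'$.

For $\vartheta\in I'$, trace the ray back from $x$ through these collisions and a further distance $g/2$. Parametrize this piece in the forward direction by $s\in[s_0,0]$, with $s=0$ at $x$. Each flight differs in length from the corresponding flight of $\gamma$ by at most $4$, so $|s_0|\lesssim T$.

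At $s_0$, prescribe any convex combination of the values that the five quantities take at the corresponding points of $\gamma$ and $\gamma'$. In particular, $1/(2T)\le b(s_0)\le2/g$. Solve Eqs. (2.1), (3.4) and (3.5) along the piece. The bounds (3.6) hold for these solutions by the same proof. Also $b\gtrsim1/T$, because $1/b$ grows at most at unit rate. Put

$$\Lambda(s)=\exp\int_s^0b\,ds' .$$

*Dependence on the direction.* Let a dot denote $\partial_\vartheta$ at fixed $s$ and fixed initial values. The piece is displaced transversally at the rate $\tilde B$, the width of the pencil launched from $x$, and it turns at the rate $|\partial_s\tilde B|$. Both $\tilde B$ and $1/\Lambda$ solve the linear equation for the width of a pencil. Constancy of their Wronskian gives

$$b\tilde B+|\partial_s\tilde B|=\Lambda,\qquad\text{and so}\qquad\tilde B\lesssim T\Lambda .$$

At a collision, $|\dot s_c|=\tilde B|\tan\phi|$ and $|\dot\phi|\le\sigma\tilde B+\Lambda$. Both are $O(T^6\Lambda)$. Differentiating $\sigma$, $\tan\phi$, or one of the factors containing $W$ therefore multiplies its bound in (3.2) by $O(T^{11}\Lambda)$.

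In flight we have

$$\partial_s\frac{\dot b}{\Lambda}=-b\,\frac{\dot b}{\Lambda},\qquad
\partial_s\frac{\dot z}{\Lambda}=-(\ell_z-1)\,b\,\frac{\dot z}{\Lambda}+\frac{\dot H_z-\ell_z\dot bz}{\Lambda}\quad(z\neq b).\tag{3.8}$$

At a collision $[\dot z]=d[z]/d\vartheta-\dot s_c[\partial_sz]$, and initially $\dot z=-\dot s_0\,\partial_sz$. Since $|\partial_sz|\lesssim T^5M_z$, every term due to a shift of $s_c$ or $s_0$ is $O(T^{11}M_z\Lambda)$.

The jumps of $\dot b$ are thus $O(T^{16}\Lambda)$, and Eq. (3.8) gives $|\dot b|\lesssim T^{17}\Lambda$. We now show, in the order of the list (3.6), that

$$|\dot z|\lesssim T^{18}M_z\Lambda .\tag{3.9}$$

If this holds for the preceding quantities, differentiation multiplies the bound $M_z/T$ on each monomial by $O(T^{18}\Lambda)$. So $\dot H_z$, $\dot bz$ and $[\dot z]$ are all $O(T^{17}M_z\Lambda)$. Integrating Eq. (3.8), with $\ell_z\ge1$, proves (3.9).

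*Dependence on the initial values.* Now fix $\vartheta$ and differentiate along the segment joining the two sets of initial values. Equation (3.8) still holds, and the geometry does not vary. Initially $|\dot b|\lesssim1$ and $|\dot z|\lesssim M_z$. The same induction gives

$$|\dot b|\lesssim\frac{\Lambda}{\Lambda(s_0)},\qquad|\dot z|\lesssim\frac{TM_z\Lambda}{\Lambda(s_0)} .\tag{3.10}$$

*Choice of a direction.* At an end of $I'$, either some collision has $|\sin\phi|=1-\delta^2$, or the limiting piece is tangent to a disk. In both cases the piece, followed backward from that event, crosses a whole ring. Its optical depth is then at least $3G$, by Eq. (2.2). In the direction of $\gamma$ the depth is at most $2G$.

The derivative of the depth with respect to $\vartheta$ is bounded by $\int|\nabla W|\tilde B\,ds\lesssim T^{18}\Lambda(s_0)$. By the mean value theorem, there is a direction $\vartheta_*\in I'$ at which

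$$1/\Lambda(s_0)\lesssim T^{17}|I_w| .$$

Start from $\gamma$, turn the direction to $\vartheta_*$, change the initial values there, and then turn to the direction of $\gamma'$. Since $\Lambda(0)=1$, Eqs. (3.9) and (3.10) show that each step changes $z(x)$ by $O(T^{18}M_z|I_w|)$. ∎

### D. Sums over rays with a common ending

Assign complex numbers $\xi_\gamma$ to the regular rays arriving at $x$, and define

$$\xi_w=\sum_{\gamma\in w}\xi_\gamma,\qquad|\xi|_*^2=\sum_w|\xi_w|^2 .$$

The last sum includes the empty word. This norm retains the cancellations within each partial sum.

**Lemma 3.** *Suppose that $|\mu_\gamma|\le A$, and that $|\mu_\gamma-\mu_{\gamma'}|\le A|I_w|$ whenever $\gamma,\gamma'\in w\neq\varnothing$. Then $|\mu\xi|_*\lesssim T^2A\,|\xi|_*$.*

*Proof.* Consider only words that contain one of the rays. For each such word choose a ray in it, and let $\mu_w$ be the value of $\mu$ on that ray. If there is a ray whose entire itinerary is $w$, choose that one. It is unique by Lemma 1.

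Let $w^-$ be $w$ without its earliest disk, and put $d_w=\mu_w-\mu_{w^-}$. Telescoping along each itinerary gives

$$(\mu\xi)_w=\mu_w\xi_w+\sum_{w'\succ w}d_{w'}\xi_{w'},$$

where $w'$ runs over the longer words that end with $w$.

With $|I_\varnothing|=2\pi$, we have $|d_w|\le A|I_{w^-}|$. Each word has $O(T^2)$ extensions by one disk, and all words have length $O(T)$. Equation (3.7) therefore gives $\sum_w|d_w|^2\lesssim T^3A^2$. Each $d_{w'}$ occurs for $O(T)$ words $w$. The matrix in the last sum thus has Hilbert–Schmidt norm $O(T^2A)$. ∎

By Eq. (3.3) and Lemma 2, the hypothesis holds for $V$ with $A\lesssim T^{52}$.

We need three more multipliers at a point $x$ on the boundary of a disk $c$. Let $\nu$ be the normal pointing into $\Omega$, and let $\gamma c$ be the reflection of an arriving ray $\gamma$. Set

$$\mu^\pm_\gamma=\partial_\nu\ln a_\gamma\pm\partial_\nu\ln a_{\gamma c}.$$

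These are linear combinations of $b^-$, $b^-+2\sigma$, $\alpha_1^-$ and $\alpha_1^-+\sigma\tan\phi$, with coefficients proportional to $\cos\phi$ or $\sin\phi$. They also satisfy the hypothesis with $A\lesssim T^{52}$. For $\sigma$ itself, $A=\delta^{-2}$ suffices. Hence

$$|V\xi|_*,\ |\mu^\pm\xi|_*\lesssim T^{54}|\xi|_*,\qquad|\sigma\xi|_*\lesssim T^{12}|\xi|_* .\tag{3.11}$$

## IV. Energy balance for the interfering waves

### A. An auxiliary wave equation

It is convenient to work with waves that all travel at unit speed. We introduce an auxiliary time $\tau\in J=[-2T,0]$ and the damped wave operator

$$\mathcal L=\partial_\tau^2-\Delta+2W\partial_\tau .$$

Let $f$ be a smooth profile that vanishes on $[2T,\infty)$. Norms of profiles are taken on $(0,2T)$. Since $|\nabla L|=1$ and $2\nabla a\cdot\nabla L+a\Delta L=-2Wa$,

$$\mathcal L\{a\,f(L-\tau)\}=-V\,a\,f(L-\tau).\tag{4.1}$$

Choose smooth cutoffs $\chi_1$ and $\zeta$. The first equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The second equals $0$ on $[0,g/4]$ and $1$ on $[g/2,\infty)$. By Lemma 1 we may label rays by their itineraries. Define

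$$u_\gamma(x,\tau)=(-1)^{N_\gamma}\zeta(L_\gamma)\,\chi_1(\Theta_\gamma/G)\,a_\gamma\,f(L_\gamma-\tau),\qquad u_w=\sum_{\gamma\in w}u_\gamma,$$

with $u_\gamma=0$ where the ray does not exist.

These functions are smooth on $\overline\Omega\times J$. Indeed, a ray depends smoothly on its end point because $B>0$, and by Eq. (2.2) a limit of regular rays has no tangency. They are compactly supported in $x$ and vanish near $\tau=-2T$. On the boundary of a disk $c$ we have $u_{\gamma c}=-u_\gamma$. The full sum $u_\varnothing$ therefore satisfies the Dirichlet condition exactly.

Let $\partial_w$ be the boundary of the last disk of $w$. We measure all the partial sums at once by

$$X(f)^2=\sum_w\|u_w\|^2_{L^2(\Omega\times J)}+\sum_{w\ne\varnothing}\|u_w\|^2_{L^2(\partial_w\times J)} .$$

Derivatives of $\zeta$ affect only the direct ray. With $r=|x-y|$, they produce the source

$$S=-[\Delta,\zeta(r)]\,\{r^{-1/2}f(r-\tau)\},$$

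where the square bracket is a commutator. Derivatives of $\chi_1$ are supported where $\Theta\ge G$. Their contributions can be added in absolute value, since the count $e^{C_1T}$ is multiplied by $e^{-G}$ and by powers of $T$.

Equations (4.1) and (3.11) now give $\mathcal Lu_\varnothing=R_\varnothing+S$, and $\mathcal Lu_w=R_w$ for $w\neq\varnothing$, with

$$\Big(\sum_w\|R_w\|_{L^2(\Omega\times J)}^2\Big)^{1/2}\lesssim T^{54}X(f)+e^{-T/2}\|f\|_{H^1}.\tag{4.2}$$

### B. The closed estimate

**Lemma 4.** *For every profile $f$,*

$$X(f')\lesssim T^{89}X(f)+T^{35}\|f\|_{H^1}.\tag{4.3}$$

*Proof.* Put $Z=T^{54}X(f)+\|f\|_{H^1}$. The waves with profile $f'$ are $-\partial_\tau u_w$, so we must bound these by $O(T^{35}Z)$.

The energy $E(u)=\int_\Omega(|\partial_\tau u|^2+|\nabla u|^2)$ satisfies

$$\frac12\frac{dE}{d\tau}\le\operatorname{Re}\int_\Omega\overline{\partial_\tau u}\,\mathcal Lu-\operatorname{Re}\int_{\partial\Omega}\overline{\partial_\tau u}\,\partial_\nu u .\tag{4.4}$$

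For the full sum the boundary term vanishes, and

$$\mathcal E_0\equiv\sup_JE(u_\varnothing)\lesssim TZ^2 .$$

It remains to estimate

$$\mathcal E=\sup_J\sum_{w\ne\varnothing}E(u_w),\qquad Q^2=\sum_{w\ne\varnothing}\|\partial_\tau u_w\|^2_{L^2(\partial_w\times J)} .$$

*Reflection.* Fix a disk $c$ and a word $w$ that does not end with $c$. Let $u_w^{\rm in}$ be the part of $u_w$ whose itineraries do not end with $c$. It equals $u_w$ if $w\ne\varnothing$, and $u_\varnothing-u_c$ if $w=\varnothing$. On $\partial c$ we have $u_{wc}=-u_w^{\rm in}$. Since $\partial_\nu L_{\gamma c}=-\partial_\nu L_\gamma=\cos\phi_\gamma$,

$$\begin{aligned}
\mathcal N_{wc}&\equiv\partial_\nu(u_w^{\rm in}+u_{wc})=\sum_{\gamma\in w}\big(2\cos\phi_\gamma\,\partial_\tau u_\gamma+\mu^-_\gamma u_\gamma\big),\\
\varepsilon_{wc}&\equiv\partial_\nu(u_w^{\rm in}-u_{wc})=\sum_{\gamma\in w}\mu^+_\gamma u_\gamma .
\end{aligned}$$

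The sums are over arriving rays. We have omitted terms containing $\chi_1'$, whose total norm is again $O(e^{-T/2}\|f\|_{H^1})$.

Let $\|\mathcal N\|$ and $\|\varepsilon\|$ be the $L^2$ norms on $\partial c\times J$, square-summed over all words $wc$. The boundary part of $X(f)^2$ is exactly the integral of $|(u_\gamma)|_*^2$ for the arriving rays. We apply Eq. (3.11) to $\mu^\pm$, and then to $\sigma$ in order to remove the factor $\cos\phi$. This gives

$$\|\varepsilon\|\lesssim Z,\qquad Q\lesssim T^{12}(\|\mathcal N\|+Z).\tag{4.5}$$

*Normal derivatives.* Let $u$ vanish on $\partial c$ and near $\tau=-2T$. Let $E_c$ be its energy in the collar of width $g/3$ around $c$. The Rellich identity for the wave equation [13] gives

$$\|\partial_\nu u\|^2_{L^2(\partial c\times J)}\lesssim E_c(0)+\int_JE_c\,d\tau+\int_J\int_{\rm collar}|(\partial_\tau^2-\Delta)u|\,|\nabla u| .$$

It follows on multiplying $(\partial_\tau^2-\Delta)u$ by the derivative of $\bar u$ along a vector field that extends $\nu$ and is supported in the collar, and integrating by parts.

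Apply this inequality to $u_w^{\rm in}+u_{wc}$. The collars are disjoint, and $W\lesssim T^6$. Summing first over the words of one letter and then over all words, we obtain

$$\sum_c\|\mathcal N_c\|^2\lesssim T^7\mathcal E_0+Z^2\lesssim T^8Z^2,\qquad\|\mathcal N\|^2\lesssim T^7\mathcal E+T^8Z^2 .\tag{4.6}$$

With Eq. (4.5), this yields

$$Q\lesssim T^{31/2}\mathcal E^{1/2}+T^{16}Z .\tag{4.7}$$

*Cancellation of fluxes.* Sum Eq. (4.4) over the nonempty words. On $\partial c$, pair each nonempty word $w$ that does not end with $c$ with the word $wc$. The boundary integrands of a pair add up to $-\overline{\partial_\tau u_{wc}}\,\varepsilon_{wc}$. In physical terms, the energy lost by $u_w$ is gained by $u_{wc}$, up to this lower-order term.

The only unpaired word is $c$ itself, and $\partial_\nu u_c=(\mathcal N_c-\varepsilon_c)/2$. The first bound in (4.6) controls this term without reference to $\mathcal E$. Hence

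$$\mathcal E\lesssim T^{1/2}Z\,\mathcal E^{1/2}+T^4ZQ\lesssim T^{39/2}Z\,\mathcal E^{1/2}+T^{20}Z^2 .$$

It follows that $\mathcal E^{1/2}\lesssim T^{39/2}Z$, and Eq. (4.7) gives $Q\lesssim T^{35}Z$. Finally, $X(f')^2\le2T(\mathcal E_0+\mathcal E)+Q^2$. ∎

### C. Rapidly oscillating profiles

Lemma 4 bounds a derivative at the cost of a factor $T^{89}$, whereas differentiating a wave of frequency $k$ multiplies it by $k\gg T^{89}$. We exploit this difference by iteration. For $1\le t\le T$, define

$$F_0(L)=\frac{k}{2\pi it}L^{1/2}\chi(L/t)\,e^{ikL^2/2t},\qquad F_{j+1}(L)=\int_L^\infty F_j(L')\,dL' .$$

We first show that, with a constant independent of $j$,

$$\|F_j\|_{L^2}\lesssim k\,(4/k)^j,\qquad0\le j\le T+2 .\tag{4.8}$$

Consider $\hat F_0(\kappa)=\int F_0\,e^{-i\kappa L}dL$ for $|\operatorname{Re}\kappa|\le k/4$ and $|\operatorname{Im}\kappa|\le1$. With $L=tv$, its phase is $kt(v^2/2-v\operatorname{Re}\kappa/k)$. The expression in parentheses has derivative at least $1/4$ on the support of $\chi$, and we take it as the integration variable. This analytic substitution preserves the Gevrey class. The $n$th derivative of the resulting amplitude is at most $k\,e^{CT}C^n(n!)^2$. Integrating by parts $n$ times, with $n$ a small multiple of $\sqrt k$, gives $|\hat F_0(\kappa)|\lesssim e^{-c_*\sqrt k}$ for some $c_*>0$.

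Now

$$F_j(L)=\frac1{2\pi}\int(-i\kappa)^{-j}\hat F_0(\kappa)\,e^{i\kappa L}\,d\kappa,$$

where the contour follows the real axis and passes above $0$ on the unit semicircle. By Plancherel's theorem, the part with $|\kappa|\ge k/4$ has norm at most $(4/k)^j\|F_0\|_{L^2}\lesssim k(4/k)^j$. The rest has norm $O(kTe^{-c_*\sqrt k})$, which is smaller because $T\ln k\ll\sqrt k$. This proves (4.8).

Put $Y_j=(k/4)^{j-1}X(F_j)$. Lemma 4, applied to $f=F_{j+1}$, gives for large $k$

$$Y_j\le k^{-1/2}Y_{j+1}+CT^{35},\qquad1\le j\le\lceil T\rceil .$$

Adding all rays in absolute value gives the crude bound $Y_j\lesssim e^{CT}$ for $j\le T+2$. After $\lceil T\rceil$ iterations, $Y_1\lesssim T^{35}+k^{-T/2}e^{CT}$. Therefore

$$X(F_1)\lesssim T^{35}.\tag{4.9}$$

The exponential bound has been replaced by a polynomial one. This is the estimate that takes us beyond logarithmic times.

## V. Comparison with the exact evolution

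### A. A point source

Define

$$h(s)=2\Big(\frac{k}{2\pi it}\Big)^{1/2}\chi(s/t)\,e^{iks^2/2t}.$$

Let $\Phi_y$ be the retarded solution of $\mathcal L\Phi_y=h(-\tau)\delta_y$ with Dirichlet conditions, where $\delta_y$ is the point mass at $y$. In the empty plane, without absorption, the solution would be

$$\Phi^0(r,\tau)=\frac1{2\pi}\int_0^\infty\frac{h(L+s)}{\sqrt{s(2r+s)}}\,ds,\qquad L=r-\tau .$$

The support of $1-\zeta(r)$ meets neither a disk nor a ring. Hence $\Phi_y=(1-\zeta)\Phi^0+\Phi^1$, where $\Phi^1$ is the retarded Dirichlet solution with the smooth source $-[\Delta,\zeta]\Phi^0$.

We use the standard end point expansion [14]. For a smooth, compactly supported amplitude $A$ and a phase whose derivative is bounded below by a positive constant,

$$\int_0^\infty s^{-1/2}A(s)e^{ik\varphi(s)}ds=\Big(\frac{\pi i}{k\varphi'(0)}\Big)^{1/2}A(0)e^{ik\varphi(0)}+O(k^{-3/2}).$$

Here $\varphi=(L+s)^2/2t$, and $1/2\le\varphi'\le3/2$ on the support of the amplitude. That support has length at most $T$, which costs at most a factor $T$ in the remainder. Uniformly for $g/4\le r\le g/2$ and $\tau\in J$, we obtain

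$$\Phi^0=\frac{\chi(L/t)\,e^{ikL^2/2t}}{2\pi\sqrt{rL}}+O(T/k),\qquad\partial_r\Phi^0=-r^{-1/2}F_0(L)+O(T).$$

Integration by parts shows that $r^{-1/2}F_1(L)$ and its radial derivative have the same expansions. So for $f=F_1$, the source $S$ differs from that of $\Phi^1$ by $O(T)$ on a fixed annulus.

By Eqs. (4.2), (4.8) and (4.9), $\mathcal L(u_\varnothing-\Phi^1)$ has norm $O(T^{89})$ in $L^2(\Omega\times J)$. The difference has zero initial and boundary values. Equation (4.4) then gives $\|\partial_\tau(u_\varnothing-\Phi^1)\|\lesssim T^{90}$ at $\tau=0$.

At that time $\partial_\tau u_\varnothing$ is the sum (2.3) with the extra factors $\chi_1(\Theta_\gamma/G)$. Removing them changes it by $O(ke^{-T/2})$ in norm. Also $(1-\zeta)\partial_\tau\Phi^0=O(1)$ at $\tau=0$. This follows by integration by parts, since $h(r+s)$ vanishes for $r,s\le1/4$. Thus

$$\|K(\cdot,y;t)-\partial_\tau\Phi_y(\cdot,0)\|\lesssim T^{90},$$

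uniformly in $y$ and $t$. Integrating against $\psi(y)$ gives

$$\|K(t)\psi-\partial_\tau\Phi(0)\|\lesssim T^{90}\|\psi\|_{L^1},\tag{5.1}$$

where $\Phi$ is the retarded Dirichlet solution of $\mathcal L\Phi=h(-\tau)\psi$.

### B. Removing the absorption

Let $\Psi$ solve the same problem with $W=0$. Then

$$\partial_\tau\Psi(\tau)=\int_0^{2T}h(s-\tau)\cos(sP)\psi\,ds,\qquad\tau\le0 .\tag{5.2}$$

Completing the square in the Fourier transform of $h$ gives, uniformly for real $\kappa$,

$$\hat h(\kappa)=2e^{-it\kappa^2/2k}\big(e^{i\partial^2/2kt}\chi\big)(\kappa/k)=2e^{-it\kappa^2/2k}\big(\chi(\kappa/k)+O(1/k)\big).$$

By the spectral theorem,

$$\partial_\tau\Psi(0)=\tfrac12\big(\hat h(P)+\hat h(-P)\big)\psi=U(t)\chi(P/k)\psi+O(1/k).\tag{5.3}$$

The difference $\Xi=\Phi-\Psi$ obeys $\mathcal L\Xi=-2W\partial_\tau\Psi$. Therefore

$$\frac{dE(\Xi)}{d\tau}=-4\int W|\partial_\tau\Xi|^2-4\operatorname{Re}\int W\,\overline{\partial_\tau\Xi}\,\partial_\tau\Psi\le\int W|\partial_\tau\Psi|^2 .$$

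Equation (5.2) is a convolution in time, and $\hat h$ is bounded. Plancherel's theorem gives

$$\|\partial_\tau\Xi(0)\|^2\le\int_J\|W^{1/2}\partial_\tau\Psi\|^2d\tau\lesssim\Gamma(\psi).\tag{5.4}$$

Equations (5.1), (5.3) and (5.4) prove Theorem 1. ∎

### C. Gaussian packets

For $\psi=\psi_{q,v}$, direct calculation gives

$$\|\psi\|_{L^1}\lesssim k^{-1/2},\qquad\|(P^2-k^2|v|^2)\psi\|\lesssim k^{3/2}.$$

The part of $\psi$ with $P$ outside $[3k/4,5k/4]$ thus has norm $O(k^{-1/2})$. The first three terms in Theorem 1 are therefore $O(T^{-10})$. The last does not depend on $t$, so it remains to show that $\mathbb E\,\Gamma\lesssim1/T$.

Waves propagate at unit speed. In $\Gamma$ we may therefore replace $W$ by its restriction $W_T$ to the $O(T^2)$ rings within distance $2T$ of the supports of the packets. We have

$$\int W_T\,dx\lesssim T^2G\delta\lesssim T^{-2}.$$

The packets resolve the identity on the whole plane:

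$$\int|\psi_{q,v}\rangle\langle\psi_{q,v}|\,dq\,dv=(2\pi/k)^2 .\tag{5.5}$$

Since the ensemble has a bounded density, $\hat\rho=\mathbb E\,|\psi_{q,v}\rangle\langle\psi_{q,v}|$ has operator norm $O(k^{-2})$. So does $\cos(sP)\hat\rho\cos(sP)$, for every $s$. No information about the long-time dynamics is needed for this step.

Let $\Pi$ be the spectral projector onto $P\le2k$, so that $\Pi\le e^4e^{-P^2/k^2}$. The Dirichlet heat kernel is bounded by the free one, whose diagonal value here is $k^2/4\pi$. Splitting $\psi$ with $\Pi$, we find

$$\mathbb E\|W_T^{1/2}\cos(sP)\psi\|^2\lesssim k^{-2}\operatorname{Tr}\big(W_T^{1/2}\Pi W_T^{1/2}\big)+\frac{\sup W}{k}\lesssim\int W_T\,dx+\frac{T^6}{k}\lesssim T^{-2}.$$

Integration over $0\le s\le2T$ proves Eq. (2.4) in the plane.

For a torus, lift the disks to a periodic array. The sum over paths and the solution $\Phi$ on the torus are the periodizations of those in the plane. The difference in Eq. (5.1) is supported in a ball of radius $O(T)$, and every nonzero period has length at least $2$. Periodization therefore increases its norm by at most a factor $O(T)$, leaving an error $O(T^{-9})$.

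The remaining steps can be carried out on the torus itself. The bound $\|\hat\rho\|\lesssim k^{-2}$ persists, because all the packets are supported in one fixed bounded set, on which periodization is a bounded operator. The diagonal of the periodized heat kernel is still $O(k^2)$. This completes the proof of Theorem 2. ∎

## VI. Correlation functions and the Loschmidt echo

We state the applications for the plane, extending all wave functions by zero inside the disks. Write $\psi=\psi_{q,v}$ and $\epsilon=\sup_{1\le t\le T}\|U(t)\psi-K(t)\psi\|$.

Consider first the amplitude for a transition from $\psi$ to another packet. By Eq. (5.5),

$$\frac{\int|\langle\psi_{q',v'}|U(t)-K(t)|\psi\rangle|^2\,dq'dv'}{\int|\langle\psi_{q',v'}|U(t)|\psi\rangle|^2\,dq'dv'}\le\epsilon^2 .$$

Since $\mathbb E\,\epsilon^2\lesssim1/T$, the sum over paths gives these correlation functions, including their phases, with a small relative error in the mean square. This remains true when the packet has spread over many scatterers and each amplitude is small.

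Next consider a second array of disks, with propagators $U'$ and $K'$. We assume that it also has gaps at least $g$, and that the centers of the packets are at distance at least $2g$ from its disks. It may, for example, be obtained by displacing the disks of the first array by amounts that depend on $k$. The Loschmidt echo is

$$M(t)=|\langle U'(t)\psi|U(t)\psi\rangle|^2 .$$

Semi-classical theories of the echo [15] begin by replacing such an overlap by a double sum over paths. With the weights of Eq. (2.3), this sum is $\langle K'(t)\psi|K(t)\psi\rangle$. If $\epsilon'$ is the error for the second array, the two overlaps differ by at most $\epsilon+\epsilon'+\epsilon\epsilon'$. Theorem 2 gives

$$\mathbb E\sup_{1\le t\le T}\big|\langle U'(t)\psi|U(t)\psi\rangle-\langle K'(t)\psi|K(t)\psi\rangle\big|\lesssim T^{-1/2}.$$

In Ref. [1], long echo times were reached for a change of mass, where the two Hamiltonians commute. No such relation is needed here. The error is additive, so the formula is informative while the echo amplitude is large compared with $T^{-1/2}$. It does not justify the further diagonal approximation used to derive the Lyapunov decay of the echo.

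## VII. Summary

We have shown that classical paths, with amplitudes given by Sinai's curvature equations, determine the evolution of most wave packets in the planar Lorentz gas up to the time $k^{1/200}$. This exceeds every power of the Ehrenfest time as $k\to\infty$. Only the leading semi-classical order is used, and no diffracted rays are needed. The disks may shadow one another, and the horizon may be finite or infinite.

The result has several limits. The exponent comes from crude bounds and is far too small for numerical use; it establishes that the time of validity is at least algebraic. The weight $e^{-\Theta}$ is essential to our proof, and we make no claim for the unweighted sum with sharp shadows. Theorem 2 allows a small exceptional set of packets, so a prescribed packet, such as one on a periodic orbit, requires a separate estimate of $\Gamma$ in Theorem 1. Finally, Lemma 3 uses the fact that directions in the plane form a circle. Hard spheres in three dimensions would require an additional argument.
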